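\documentclass{amsart}
\usepackage{amsmath, amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\numberwithin{equation}{section}

\newcommand{\Rc}{\mathrm{Ric}}
\newcommand{\Rm}{\mathrm{Rm}}
\newcommand{\ric}{\mathrm{ric}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\ddb}{i\partial\bar\partial}

\begin{document}
\title{A sharp local curvature estimate for the Ricci flow}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We bound the curvature of a Ricci flow at the center of a ball of radius $r$ by $16\max\{\Lambda,r^{-2}\}\exp(c\int K\,dt)$, where $\Lambda$ bounds the initial curvature and $K(t)$ bounds the Ricci tensor on the ball. Exponential growth does occur in every dimension $n\geq4$. Moreover, there is a closed solution with Type I Ricci curvature and a Type II singularity, which answers a question of X.~Chen. We also test the hypothesis on the Ricci tensor. A local bound on the scalar curvature cannot replace it in any dimension $n\geq5$. Uniform equivalence of the metrics can replace it when $n\leq4$, and cannot when $n\geq8$.
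\end{abstract}

\maketitle

\section{Introduction}

Consider a smooth, possibly incomplete, solution of the Ricci flow
\begin{equation}
\frac{\partial}{\partial t}g=-2\Rc(g)
\end{equation}
on an $n$-dimensional manifold $M$. We write $B_t(x,r)$ for the balls of $g(t)$, and $|\Rc|$ for the largest absolute value of an eigenvalue of the Ricci tensor. On a closed manifold, the solution can be continued as long as $\Rm$ stays bounded \cite{Hamilton}, and \v{S}e\v{s}um \cite{Sesum} showed that a bound on $\Rc$ is enough. Kotschwar, Munteanu and Wang \cite{KMW} made her theorem local and quantitative. If $B=B_0(x_0,A/\sqrt K)$ is relatively compact, $|\Rm|\leq\Lambda$ on $B$ at time zero, and $|\Rc|\leq K$ on $B\times[0,T]$, they prove
\begin{equation}\label{eq:kmw}
|\Rm|(x_0,T)\leq ce^{c(KT+A)}\Big(1+\Big(\frac{\Lambda}{K}\Big)^{\alpha}+\Big(\frac1{KT}+\frac1{A^2}\Big)^{\beta}\Big)\Big(K+\frac K{A^2}+\Lambda\Big)
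\end{equation}
with dimensional constants $c$, $\alpha$, $\beta$.

Hsu \cite{Hsu} gave another proof of an estimate of this kind. C.-W.~Chen \cite{Chen} obtained bounds which use the injectivity radius in place of $\Lambda$, and Buzano and Di~Matteo \cite{BDM} studied the blow-up of $\Rc$ near individual singular points. In the global setting, B.~Wang \cite{Wang} had earlier bounded the growth of $\sup_M|\Rm|$ by an exponential of $\int\sup_M|\Rc|\,dt$. His result concerns complete $\kappa$-noncollapsed solutions of bounded curvature, and his constant depends on $\kappa$, although the removal of this dependence is announced in \cite{Wang}. He \cite{He} proved that a closed solution extends if $\int_0^T|\Rc|(x,t)\,dt$ is a continuous function of $x$. According to two recent preprints of OpenAI, closed solutions with bounded scalar curvature extend in dimension four \cite{OAI4}, but need not extend in sufficiently high dimensions \cite{OAI}.

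In this paper we find the correct form of \eqref{eq:kmw} and examine how far its hypothesis can be relaxed. Our main estimate is linear in the initial curvature and involves only the time integral of the Ricci bound.

\begin{theorem}\label{Main}
Let $(M^n,g(t))$, $0\leq t\leq T$, be a smooth Ricci flow, and let $B=B_0(x_0,r)$ be relatively compact in $M$. Suppose that $|\Rm|(\cdot,0)\leq\Lambda$ on $B$, and that $|\Rc|(\cdot,t)\leq K(t)$ on $B$ for an integrable function $K$. Then
\begin{equation}\label{eq:main}
|\Rm|(x_0,T)\leq16\max\{\Lambda,r^{-2}\}\exp\Big(c\int_0^TK(t)\,dt\Big),
\end{equation}
where $c$ depends only on $n$.
\end{theorem}

Under the assumptions of \eqref{eq:kmw}, the bound is $16\max\{\Lambda,K/A^2\}e^{cKT}$. Letting $r\to\infty$, and recalling that $\sup_M|\Rm|\geq1/(8(T-t))$ before a singular time $T$ \cite[Lemma 8.7]{CLN}, we also strengthen the subsequential lower bound for $\Rc$ in \cite[Theorem 2]{KMW}.

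\begin{corollary}
Let $g(t)$ be a complete solution on $[0,T)$, $T<\infty$, whose curvature is bounded on compact subintervals but not on $[0,T)$. Put $\Lambda=\sup_M|\Rm|(\cdot,0)$. Then, for every $t<T$,
\[
\int_0^t\sup_M|\Rc|(\cdot,s)\,ds\geq\frac1c\log\frac1{128\Lambda(T-t)}.
\]
\end{corollary}

When $n\leq3$ the Ricci tensor determines $\Rm$, and one might hope that the exponential in \eqref{eq:main} can be avoided in general. A well-known version of this hope is X.~Chen's question, recorded in \cite{Wang}, of whether a closed solution with $|\Rc|\leq C/(T-t)$ must satisfy $|\Rm|\leq C'/(T-t)$. The exponential cannot be avoided, and the answer to the question is no.

\begin{theorem}\label{Growth}
\begin{enumerate}
\item[(a)] For each $n\geq4$ there are a complete solution on $M^n\times[0,\infty)$, with bounded curvature on finite time intervals, and a point $x_0$, such that
\[
|\Rc|\leq1,\qquad\liminf_{t\to\infty}\frac1t\log|\Rm|(x_0,t)\geq2.
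\]
\item[(b)] For each $n\geq18$ there are a closed solution on $M^n\times[0,T)$, $T<\infty$, a point $x_0$, and constants $C,\delta>0$, such that
\[
|\Rc|\leq\frac C{T-t},\qquad|\Rm|(x_0,t)\geq\frac1{C(T-t)^{1+\delta}}.
\]
\end{enumerate}
\end{theorem}

The example in (b) is a K\"ahler--Ricci flow on a Fano manifold. Type II singularities of such flows were found by Li, Tian and Zhu \cite{LTZ}; see also \cite{Delcroix,MT}. The new point is the bound on $\Rc$.

One would most like to replace $\Rc$ by the scalar curvature $R$ in Theorem \ref{Main}. Failing that, one could ask for an $L^q$ bound in space, or integrate in time before taking the supremum over $B$. One could also expect the best constant to be $c=2$, since lengths shrink at most by the factor $\exp(-\int K)$. None of these improvements holds in general.

\begin{theorem}\label{Weak}
For each $n\geq5$ there are a smooth solution on $M^n\times[0,T)$, $T<\infty$, and a point $x_0$, such that $|\Rm|(x_0,t)\to\infty$ as $t\nearrow T$, while
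\[
\sup_{M\times[0,T)}|R|<\infty,\qquad\sup_{t<T}\int_M|\Rc|^q\,dv_{g(t)}<\infty\quad\text{for all }1\leq q<\infty.
\]
If $n\geq8$, the solution can be chosen so that, in addition, for some $C$,
\[
\sup_{x\in M}\int_0^T|\Rc|(x,t)\,dt<\infty,\qquad|\Rm|(x_0,t)\geq\frac1C\exp\Big(8\int_0^t\sup_M|\Rc|\,ds\Big).
\]
\end{theorem}

As in the constructions of Stolarski \cite{Stolarski} and of \cite{OAI}, the singularity forms by the shrinking of a Ricci-flat cap. Our solutions are incomplete, which is allowed in \eqref{eq:kmw} and \eqref{eq:main}, and this freedom lets us reach dimension five. They do not settle the scalar curvature problem for closed manifolds of low dimension.

The metrics in the second part of Theorem \ref{Weak} stay uniformly equivalent up to the singular time. This is impossible for the K\"ahler--Ricci flow, by the interior estimates of Sherman and Weinkove \cite{SW}. Using Bamler's structure theory \cite{Bamler}, we show that it is also impossible in dimension four.

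\begin{theorem}\label{Four}
Let $n\leq4$, and let $g(t)$, $B$ and $\Lambda$ be as in Theorem \ref{Main}. In place of the Ricci bound, assume that $L^{-2}g(0)\leq g(t)\leq L^2g(0)$ on $B\times[0,T]$. Then
\[
|\Rm|(x_0,T)\leq C(L)\max\{\Lambda,r^{-2}\}.
\]
\end{theorem}

On a closed manifold $R$ is bounded below, so the volume form is bounded above on finite time intervals. A lower bound for the metric then gives an upper bound, and we obtain an extension criterion.

\begin{corollary}
A closed four-dimensional solution on $[0,T)$, $T<\infty$, which satisfies $g(t)\geq\delta g(0)$ for some $\delta>0$, extends smoothly past $T$.
\end{corollary}

We do not determine the best $c(n)$. We also leave open Chen's question for $4\leq n\leq17$, and the analog of Theorem \ref{Four} for $5\leq n\leq7$.

Theorem \ref{Main} is proved in Section \ref{sec:main}, by an argument which uses neither compactness nor volume bounds. Sections \ref{sec:growth} and \ref{sec:weak} contain the examples. We construct them in dimensions $4$, $18$, $5$ and $8$; products with flat tori give the other dimensions. Theorem \ref{Four} is proved in Section \ref{sec:four}.

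\section{The main estimate}\label{sec:main}

Theorem \ref{Main} follows by iterating a statement in which $\int K$ is small and $T$ is arbitrary.

\begin{proposition}\label{Small}
There is $\varepsilon=\varepsilon(n)\in(0,\frac12)$ with the following property. If $B=B_0(x_0,r)$ is relatively compact, $|\Rm|(\cdot,0)\leq r^{-2}$ on $B$, and $\int_0^T\sup_B|\Rc|\,dt\leq\varepsilon$, then
\[
|\Rm|(x,t)\leq16\,(r-d_{g(0)}(x_0,x))^{-2}\quad\text{on }B\times[0,T].
\]
\end{proposition}

\subsection{Proof of Proposition \ref{Small}}
As in \cite{KMW}, we use that $\partial_t\Rm$ is expressed by $\nabla^2\Rc$. We estimate the latter by linear theory at the scale of the curvature, in the spirit of \cite{Wang,BZ}.

\begin{lemma}\label{Local}
Suppose that $|\Rm|\leq4$ on $\Omega\times[0,T]$, and that $B_t(x,D)$ is relatively compact in the open set $\Omega$ for all $t$, where $D\geq1$.
\begin{enumerate}
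\item[(a)] If $|\Rm|(\cdot,0)\leq\delta$ on $\Omega$, then $|\Rm|^2(x,t)\leq e^{Ct}(\delta^2+CtD^{-2})$, with $C=C(n)$.
\item[(b)] If $0<\tau\leq1$ and $\tau\leq t\leq T$, then
\[
\partial_t|\Rm|^2(x,t)\leq C(n,\tau)\int_{t-\tau}^t\sup_\Omega|\Rc|(\cdot,s)\,ds.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Let $d=d_{g(t)}(x,\cdot)$. By the evolution equation of $\Rm$ and Laplacian comparison, there is $c_1=c_1(n)$ such that, on $\{d\leq D\}$,
\[
(\partial_t-\Delta)|\Rm|^2\leq c_1|\Rm|^2,\qquad(\partial_t-\Delta)d^2\geq-c_1(1+d^2),
\]
the second inequality in the barrier sense. The function
\[
w=e^{3c_1t}\big(\delta^2+16D^{-2}(d^2+c_1t)\big)
\]
satisfies $(\partial_t-\Delta)w\geq2c_1w$, and $w\geq|\Rm|^2$ where $t=0$ or $d=D$. The maximum principle gives $|\Rm|^2\leq w$.

(b) Shi's estimates \cite{Shi} bound all derivatives of $\Rm$ on $B_t(x,\frac12)\times[t-\frac\tau2,t]$. Pull the flow back by the exponential map of $g(t)$ at $x$, to a Euclidean ball whose radius depends only on $n$. On this time interval the pulled-back metrics are uniformly positive, and all derivatives of their coefficients are bounded in terms of $n$ and $\tau$. The Ricci tensor solves the linear parabolic system $\partial_t\Rc=\Delta_L\Rc$, where $\Delta_L$ is the Lichnerowicz Laplacian. Interior estimates therefore bound $|\Rc|+|\nabla^2\Rc|$ at $(x,t)$ by a constant times the space-time $L^1$ norm of $\Rc$ on the cylinder. Since
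\[
\partial_t|\Rm|^2=\nabla^2\Rc*\Rm+\Rc*\Rm*\Rm,
\]
the claim follows.
\end{proof}

Let $F$ be the maximum of $(r-d_{g(0)}(x_0,\cdot))^2|\Rm|$ on $\overline B\times[0,T]$, attained at $(x,\bar t)$. Suppose that $F>16$, and rescale so that $|\Rm|(x,\bar t)=1$. On $\Omega=B_0(x,\sqrt F/2)\subset B$ we have $|\Rm|\leq4$ at all times, and $|\Rm|\leq1/F<1/16$ initially. Lengths change at most by the factor $e^\varepsilon<2$, so Lemma \ref{Local} applies with $D=1$.

By (a), there is $\tau=\tau(n)\leq1$ such that $|\Rm|^2(x,t)\leq\frac12$ for $t\leq\tau$. Thus $\bar t>\tau$, and integrating (b) gives
\[
\frac12\leq\int_\tau^{\bar t}\partial_t|\Rm|^2(x,t)\,dt\leq C(n,\tau)\,\tau\varepsilon.
\]
This is false if $\varepsilon(n)$ is small, and the proposition is proved.

\subsection{Proof of Theorem \ref{Main}}
Put $r_j=8^{-j}\min\{r,\Lambda^{-1/2}\}$ and $k=\lfloor\varepsilon^{-1}\int_0^TK\rfloor$. Choose $0=t_0\leq\dots\leq t_{k+1}=T$ so that the integral of $K$ over each $[t_j,t_{j+1}]$ is at most $\varepsilon$. We claim that, for $j\leq k$,
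\[
B_{t_j}(x_0,r_j)\subset B\quad\text{and}\quad|\Rm|(\cdot,t_j)\leq r_j^{-2}\text{ on this ball}.
\]
This holds for $j=0$. If it holds for $j$, Proposition \ref{Small} gives $|\Rm|(\cdot,t_{j+1})\leq64r_j^{-2}=r_{j+1}^{-2}$ on $B_{t_j}(x_0,r_j/2)$, which contains $B_{t_{j+1}}(x_0,r_{j+1})$. This proves the claim. One more application of the proposition yields $|\Rm|(x_0,T)\leq16\cdot64^kr_0^{-2}$. Hence \eqref{eq:main} holds with $c=\varepsilon^{-1}\log64$.

\section{On the rate of growth of the curvature}\label{sec:growth}

Both examples in Theorem \ref{Growth} are K\"ahler--Ricci flows which contract a Lagrangian sphere. They are symmetric enough that the scalar curvature controls the whole Ricci tensor. We write $\ric$ for the Ricci form of $\omega$, $g_\omega=\omega(\cdot,J\cdot)$ for its metric, and, in this section, $\Delta=\operatorname{tr}_\omega\ddb$ and $S=\operatorname{tr}_\omega\ric$.

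\subsection{Invariant metrics on the quadric}
We use the ansatz of Stenzel \cite{Stenzel}. On $Q=\{z\in\C^{m+1}:\sum z_j^2=1\}$, define $\rho\geq0$ by $|z|^2=\cosh\rho$. The level sets of $\rho$ are the orbits of $SO(m+1)$, and smooth invariant functions are smooth even functions of $\rho$. Let $u$ be such a function and put $\phi=u'$. In the coordinates $(\eta,\zeta)\in\C\times\C^{m-1}$ given by
\[
z=\big(\sqrt{1-\zeta\cdot\zeta}\,\cosh\eta,\ i\sqrt{1-\zeta\cdot\zeta}\,\sinh\eta,\ \zeta\big),
\]
we have $|z|^2=|1-\zeta\cdot\zeta|\cosh(\eta+\bar\eta)+|\zeta|^2$. Hence, at $\zeta=0$,
\begin{equation}\label{eq:ddb}
\ddb u=\phi'\,i\,d\eta\wedge d\bar\eta+\frac{\phi}{\sinh\rho}\sum_ji\,d\zeta_j\wedge d\bar\zeta_j.
\end{equation}
At these points the $SO(m+1,\C)$-invariant holomorphic volume form $\Omega$ is a constant multiple of $d\eta\wedge d\zeta_1\wedge\dots\wedge d\zeta_{m-1}$.

If $\phi'>0$, then \eqref{eq:ddb} is a K\"ahler form. The real sphere $\{\rho=0\}$ is totally geodesic, since it is the fixed set of complex conjugation. Its sectional curvature is $1/(2\phi'(0))$.

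Our flows will reduce to equations of the form
\begin{equation}\label{eq:phi}
\partial_s\phi=-f'+\chi\phi,\qquad e^{-f}=\frac{P(\phi)\phi'}{\sinh^{m-1}\rho}.
\end{equation}
Here $m\geq2$, $\chi\in\{0,1\}$, and $P(x)=x^{m-1}P_0(x)$, where $P_0$ is a polynomial which is positive on $[0,L)$, $L\leq\infty$. For $\gamma>0$, let
\[
\psi(x)=\frac{e^{-\gamma x}}{P(x)}\int_0^x(m-1-\chi y)P(y)e^{\gamma y}\,dy,
\]
and let $\Xi$ be a primitive of $1/\psi$. The next lemma compares $\phi$ with a soliton on the cone, of the kind constructed by Cao \cite{CaoSoliton}, whose profile is $\psi$.

\begin{lemma}\label{Barrier}
Let $\phi(\rho,s)$, $s\geq0$, be a smooth solution of \eqref{eq:phi}, odd in $\rho$, with $\phi'>0$ and $\phi<L$. Assume that $\psi>0$ on $(0,L)$, that $\Xi(\phi)-\rho\to-\infty$ as $\rho\to\infty$ uniformly in $s$, and that $f'$ is bounded on $[0,1]\times[0,\infty)$. Then
\[
\phi'(0,s)\leq Ce^{-(m-1)\gamma s/m}.
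\]
\end{lemma}

\begin{proof}
We have $\psi'+(P'/P+\gamma)\psi=m-1-\chi x$, and $\Xi(x)=\frac m{m-1}\log x+O(1)$ as $x\to0$. So $\Xi(\phi)-\rho$ attains its maximum over $\rho>0$ at each time. At a maximum point, $\phi'=\psi(\phi)$ and $\phi''\leq\psi'(\phi)\phi'$. Since $\coth\rho>1$, at that point
\[
\partial_s\phi=\frac{\phi''}{\phi'}+\frac{P'(\phi)}{P(\phi)}\phi'-(m-1)\coth\rho+\chi\phi<-\gamma\psi(\phi).
\]
Thus the maximum decreases at least at the rate $\gamma$, and $\phi(1,s)\leq Ce^{-(m-1)\gamma s/m}$. Finally, the bound on $f'$ gives
\[
P_0(0)\phi'(0,s)^m=e^{-f(0,s)}\leq C\int_0^1e^{-f}\sinh^{m-1}\rho\,d\rho=C\int_0^{\phi(1,s)}P\leq C\phi(1,s)^m.\qedhere
\]
\end{proof}

\subsection{Proof of Theorem \ref{Growth}(a)}
Take $m=2$ and $\omega(0)=\ddb(\rho^2/2)$. In terms of the standard left-invariant forms $\sigma_j$ on $SO(3)$, this metric is
\[
\tfrac12d\rho^2+2\sigma_1^2+\rho\coth(\rho/2)\,\sigma_2^2+\rho\tanh(\rho/2)\,\sigma_3^2.
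\]
It is complete. Its curvature is bounded, because the structure functions of the obvious orthonormal frame and their derivatives are bounded for $\rho\geq1$.

Let $\omega(s)$ be the maximal solution of $\partial_s\omega=-\ric$ with curvature bounded on compact time intervals \cite{Shi,ShiKahler}. It is invariant by uniqueness \cite{ChenZhu}. Its Ricci form is $\ddb f$, where $e^{-f}$ is a constant multiple of $\omega^2/(\Omega\wedge\bar\Omega)$. So $\omega(s)$ keeps the form \eqref{eq:ddb}, and \eqref{eq:phi} holds with $P(x)=x$, $\chi=0$, $L=\infty$ and $\phi(\rho,0)=\rho$. The eigenvalues of $\Rc$ are
\[
\mu_1=f''/\phi',\qquad\mu_2=f'/\phi.
\]
We will show that $|\mu_j|\leq\frac12$.

Since $\partial_sf=\Delta f=S$, the Bochner formula gives
\[
(\partial_s-\Delta)S=|\nabla\bar\nabla f|^2,\qquad(\partial_s-\Delta)(S+|\partial f|^2)=-|\nabla\nabla f|^2.
\]
At $s=0$ we have $f'=\coth\rho-1/\rho$, so $S>0$ and
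\[
S+|\partial f|^2=f''+f'/\rho+f'^2=1-f'/\rho\leq1.
\]
By Shi's estimates and $\partial_s(df)=dS$, the function $|\partial f|$ is bounded on compact time intervals. The maximum principle therefore gives $0\leq S\leq1$. Integrating $(\phi f')'=S\phi\phi'$ from $\rho=0$, we find $0\leq\mu_2\leq\frac12$. Consequently $\mu_1=S-\mu_2\geq-\frac12$, and $e^{-s/2}\rho\leq\phi\leq\rho$ for $\rho\geq0$.

Next consider $\nu=\mu_1-\mu_2$. It vanishes at $\rho=0$. It is nonpositive at $s=0$, since $f'/\rho=\sum_{k\geq1}2/(\rho^2+k^2\pi^2)$ is decreasing there. From
\[
\partial_s\mu_1=S''/\phi'+\mu_1^2,\qquad\partial_s\mu_2=S'/\phi+\mu_2^2,\qquad S'=\nu'+2\nu\phi'/\phi,
\]
and $\phi''/\phi'=\coth\rho-\phi'/\phi-f'$, we compute
\[
(\partial_s-\Delta)\nu=\Big(S-2\mu_2+\frac2\phi\Big(\coth\rho-\frac{3\phi'}\phi\Big)\Big)\nu.
\]
On compact time intervals the coefficient is bounded above. Indeed, $\coth\rho-3\phi'/\phi<0$ near $\rho=0$, and $\phi$ is bounded below elsewhere. The maximum principle gives $\nu\leq0$, so $\mu_1\leq\frac12$.

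By Theorem \ref{Main}, the solution exists for all $s\geq0$. For $\gamma<1$ we have $\psi(x)\to1/\gamma$ as $x\to\infty$, so $\Xi(\phi)-\rho\leq\Xi(\rho)-\rho\to-\infty$. Lemma \ref{Barrier} gives $\phi'(0,s)\leq C_\gamma e^{-\gamma s/2}$. The Ricci flow $g(t)=\frac12g_{\omega(4t)}$ thus satisfies $|\Rc|\leq1$, and $|\Rm|\geq C_\gamma^{-1}e^{2\gamma t}$ on the real sphere, for every $\gamma<1$.

\subsection{Proof of Theorem \ref{Growth}(b)}
The manifold is a bundle of three-dimensional quadrics over $\PP^3\times\PP^3$. Give $\C^4$ a unitary basis $e_0,\dots,e_3$ and the complex symplectic form $\sigma=e^0\wedge e^3+e^1\wedge e^2$. Let $N\to\PP^3$ be the null correlation bundle. Its fiber over a line $l$ is $l^\perp/l$, where $\perp$ refers to $\sigma$. It inherits a symplectic form and a Hermitian metric, both invariant under $Sp(2)$. The exterior tensor product $E=N\boxtimes N$ over $\PP^3\times\PP^3$ carries the nondegenerate quadratic form $q=\sigma\otimes\sigma$. We set
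\[
M=\{[z:z_0]\in\PP(E\oplus\mathcal O):q(z)=z_0^2\},
\]
where $\PP$ denotes the bundle of lines. This is a compact complex manifold of dimension $9$. The open set $M^0=\{z_0=1\}$ is a bundle with fiber $Q$, where $m=3$. The group $Sp(2)\times Sp(2)$ is transitive on the base, and the stabilizer of a point contains $SU(2)\times SU(2)$, acting on the fiber as $SO(4)$. So the orbits in $M^0$ are the level sets of $\rho$, where $|z|^2=\cosh\rho$.

Over $l=[e_0+w_1e_1+w_2e_2+w_3e_3]$, the sections $s_1=e_1+w_2e_3$ and $s_2=e_2-w_1e_3$ form a holomorphic frame of $N$ with $\sigma(s_1,s_2)=1$. The quotient norm is
\[
|a_1s_1+a_2s_2|^2=|a|^2+|a_1w_2-a_2w_1|^2-|a_1\bar w_1+a_2\bar w_2|^2+O(|w|^3).
\]
Use such frames on both factors, with coordinates $w$ and $\tilde w$. Then $z$ is a $2\times2$ matrix and $q(z)=2\det z$. For the constant matrix $z=2^{-1/2}\operatorname{diag}(e^{\rho/2},e^{-\rho/2})$ we obtain
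\[
|z|^2=\cosh\rho+\sinh\rho\,\big(|w_2|^2-|w_1|^2+|\tilde w_2|^2-|\tilde w_1|^2\big)+O(|(w,\tilde w)|^3).
\]
Let $\omega_B=4\ddb\log\big((1+|w|^2)(1+|\tilde w|^2)\big)$, which is the metric on the base with $\ric(\omega_B)=\omega_B$. Consider
\[
\omega=\omega_B+\ddb u(\rho),\qquad\phi=u'.
\]
The norm has no terms linear in $(w,\tilde w)$, so $\omega$ has no mixed terms at the point just chosen. Its vertical part is \eqref{eq:ddb}. Its horizontal part is diagonal, with entries $4+\phi$, $4-\phi$ and $4$, each occurring twice. Comparing $\omega^9$ with the invariant form $\omega_B^6\wedge\Omega\wedge\bar\Omega$, we find on $M^0$ that
\begin{equation}\label{eq:ricM}
\ric=\omega_B+\ddb f,\qquad e^{-f}=\frac{P(\phi)\phi'}{\sinh^2\rho},\qquad P(x)=x^2(16-x^2)^2.
\end{equation}

Take $\omega(0)=\omega_B+3\ddb\log(|z|^2+|z_0|^2)$. This form is smooth on $M$, and has $\phi=3\tanh(\rho/2)$. It is positive on every fiber, and $\omega(0)\geq\frac14\omega_B$ because $\phi<3$. Hence it is K\"ahler. Up to a constant, $f-u=-2\log(16-9\tanh^2(\rho/2))$. This function is smooth on $M$, since $\tanh^2(\rho/2)=(|z|^2-|z_0|^2)/(|z|^2+|z_0|^2)$. Thus $[\omega(0)]=2\pi c_1(M)$.

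The normalized flow $\partial_s\omega=-\ric+\omega$ exists for all $s\geq0$ by Cao's theorem \cite{Cao}. Its scalar curvature is uniformly bounded by Perelman's theorem \cite{ST}. The potential $u(\cdot,s)$ differs from $u(\cdot,0)$ by a smooth invariant function on $M$, and the $\rho$-derivative of such a function tends to zero as $\rho\to\infty$. So $\phi$ increases from $0$ to $3$ at every time. By \eqref{eq:ricM}, it solves \eqref{eq:phi} with $\chi=1$ and $L=3$.

Let $v=f-u$. The eigenvalues of $\ric-\omega=\ddb v$ are
\begin{equation}\label{eq:eig}
\frac{v''}{\phi'},\qquad\frac{v'}\phi,\qquad\frac{v'}{4+\phi},\qquad\frac{-v'}{4-\phi},\qquad0,
\end{equation}
all but the first with multiplicity two. Summing them gives
\[
(P(\phi)v')'=(S-9)P(\phi)\phi'.
\]
Since $49x^2\leq P(x)\leq256x^2$ on $[0,3]$, integration yields $|v'|\leq C\phi$. Every eigenvalue in \eqref{eq:eig} except the first is therefore bounded. So is the first, since the trace is bounded. Thus $\Rc$ and $f'=v'+\phi$ are uniformly bounded.

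A direct calculation gives
\[
\int_0^3(2-x)P(x)\,dx=2\cdot\frac{37143}{35}-\frac{16929}8=\frac{1773}{280}>0.
\]
(This is a barycenter inequality of the type which detects K-instability; compare \cite{Delcroix}.) For small $\gamma>0$, the function $\int_0^x(2-y)P(y)e^{\gamma y}\,dy$ is then positive at $x=3$. It increases on $[0,2]$ and decreases on $[2,3]$, so $\psi>0$ on $(0,3]$ and $\Xi$ is bounded above. Lemma \ref{Barrier} gives $\phi'(0,s)\leq Ce^{-\delta s}$ with $\delta=2\gamma/3$.

The fiber over $([e_0],[e_0])$ is a component of the fixed set of $\operatorname{diag}(i,1,1,-i)\in Sp(2)$, acting in both factors. It is therefore totally geodesic, and so is its real sphere. On that sphere $|\Rm|\geq C^{-1}e^{\delta s}$. The Ricci flow
\[
g(t)=(1-2t)\,g_{\omega(s)},\qquad s=-\log(1-2t),
\]
has the asserted properties with $T=\frac12$.

\section{On weaker bounds for the Ricci curvature}\label{sec:weak}

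To prove Theorem \ref{Weak}, we shrink a Ricci-flat metric by the factor $e^{-1/t^2}$ as $t\nearrow0$. We correct the result to a Ricci flow by solving the equations outward from the center, with the radius as the evolution variable. This is the mechanism of Tychonoff's example for the heat equation \cite{Tychonoff}.

We consider metrics $g=dr^2+a_1^2g_1+a_2^2g_2$, where $g_i$ has rank $n_i$, in two cases. Let $s_1$, $s_2$ be the eigenvalues of the intrinsic Ricci tensor of a level set of $r$.
\begin{enumerate}
\item[(I)] The manifold is $\R^3\times S^2$, $n_1=n_2=2$, the $g_i$ are unit round metrics, and $s_i=a_i^{-2}$.
\item[(II)] The manifold is $\R^8$, $n_1=3$, $n_2=4$, and $g_1$, $g_2$ are the vertical and horizontal parts of the unit round metric for the Hopf fibration $S^7\to S^4$. Here
\[
s_1=2a_1^{-2}+4a_1^2a_2^{-4},\qquad s_2=12a_2^{-2}-6a_1^2a_2^{-4}.
\]
\end{enumerate}
Put
\[
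\gamma_i=\log(a_i/r),\qquad p_i=ra_i'/a_i,\qquad H=n_1p_1+n_2p_2,\qquad X=(\gamma_1,\gamma_2,p_1,p_2).
\]
In case II the metric is smooth at $r=0$ if both $\gamma_i$ are smooth, even, and zero at $r=0$. In case I it is smooth if $\gamma_1$ has these properties and $a_2$ is smooth, even and positive.

The tangential eigenvalues of $\Rc(g)$ are $-e_1$ and $-e_2$ exactly when
\begin{equation}\label{eq:X}
r\partial_rX=F(X)+r^2(0,0,e_1,e_2),
\end{equation}
where
\[
F(X)=\big(p_1-1,\ p_2-1,\ p_1(1-H)+r^2s_1,\ p_2(1-H)+r^2s_2\big).
\]
Note that $r^2s_i$ depends only on $\gamma$. A diagonal tensor $e$ with radial eigenvalue $e_0$ and tangential eigenvalues $e_1$, $e_2$ satisfies the Bianchi identity $\operatorname{div}e=\frac12d\operatorname{tr}e$ exactly when
\begin{equation}\label{eq:bianchi}
r\partial_r\Big(e_0-\sum n_ie_i\Big)=2\sum n_ip_i(e_i-e_0).
\end{equation}
If $g$ and $e$ are smooth at $r=0$, then
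\begin{equation}\label{eq:implies}
\text{\eqref{eq:X} and \eqref{eq:bianchi} together imply }\Rc=-e.
\end{equation}
Indeed, $\Rc+e=b\,dr^2$ for a bounded function $b$. By \eqref{eq:bianchi} for this tensor, $b\,a_1^{2n_1}a_2^{2n_2}$ is constant, and it tends to zero as $r\to0$.

\subsection{Two Ricci-flat metrics}
The metric in case I is due to B\"ohm \cite{Bohm}, and the one in case II belongs to the family studied by Chi \cite{Chi}. We derive the properties that we need. Let $k=2$ in case I and $k=4$ in case II.

Let $\bar g$ be a Ricci-flat metric of the above form, with radial variable $\xi$ and data $\bar X(\xi)$. Let $u(\xi)$ be a smooth solution of $\Delta u=n$, and put
\[
h=\bar g-\nabla^2u,\qquad\bar V=1-u'/\xi.
\]
The tensor $h$ is trace free and divergence free, and represents an infinitesimal scaling of $\bar g$; compare \cite{BH}. We have
\begin{equation}\label{eq:h}
\xi\bar V'=(1+H)(1-\bar V)-n,\quad h_0=1-n+H(1-\bar V),\quad h_i=1-p_i(1-\bar V).
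\end{equation}

\begin{lemma}\label{Model}
In each case there is a complete Ricci-flat metric $\bar g$, with nonzero curvature at $\xi=0$, such that the following hold.
\begin{enumerate}
\item[(a)] The functions $F(\bar X(\xi)+Y)$, $p_i$ and $\bar V$ are analytic in $(\xi^2,Y)$ near $(0,0)$. The eigenvalues of $DF(\bar X)$ at $\xi=0$ are real and less than $k$, and $\xi^2h=O(\xi^k)$.
\item[(b)] As $\xi\to\infty$, $(\bar X,\bar V)$ converges to a linearly stable equilibrium $(X_*,0)$ of the autonomous system in $\log\xi$ which it satisfies. At $X_*$ we have $p_1=p_2=1$.
\item[(c)] In case II, $|h_j|\leq\frac14$ for $j=0,1,2$.
\end{enumerate}
\end{lemma}

\begin{proof}
In case I, use $e^{-2\gamma_2}$ as a coordinate in place of $\gamma_2$. Then $F$ is an analytic vector field with a zero at $(0,0,1,0)$, where the eigenvalues are $2,-1,-1,-2$. In case II, $F$ has a zero at $(0,0,1,1)$, with eigenvalues $2,-1,-8,-12$ and unstable eigenvector $(-4,3,-8,6)$. In both cases the unstable curve gives a solution of $\xi\bar X'=F(\bar X)$ which is analytic in $\xi^2$. We normalize it by $e^{-2\gamma_2}=\xi^2+O(\xi^4)$ in case I and $\gamma=(-4,3)\xi^2+O(\xi^4)$ in case II.

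The resulting metric is smooth, and it is Ricci-flat by \eqref{eq:implies}. In case I the orbit $\xi=0$ is a totally geodesic unit sphere. In case II the sectional curvature $-a_1''/a_1$ tends to $24$ at the origin. In the original coordinates of case I, $DF(\bar X)$ has eigenvalues $0,-1,-1,-2$ at $\xi=0$. In case II, $\nabla^2u=\bar g$ at the origin. This proves (a).

Put $y=a_1^2/a_2^2$, $z=(p_2-p_1)/H$ and $s=n_1s_1+n_2s_2$. The radial equation and the trace of the tangential equations give
\begin{equation}\label{eq:H}
\Big(\frac\xi H\Big)'=\frac{1+n_1n_2z^2}{n-1},\qquad\xi^2s=H^2\,\frac{n-2-n_1n_2z^2}{n-1}.
\end{equation}
Writing a dot for $H^{-1}\xi\partial_\xi$, we obtain the planar system
\[
\dot y=-2yz,\qquad\dot z=\frac{n-2-n_1n_2z^2}{n-1}\,(G(y)-z),\qquad G=\frac{s_2-s_1}s.
\]

In case I, $G=(y-1)/(2y+2)$, and $z\to-\frac12$ as $\xi\to0$. The function $\log(y^{1/2}+y^{-1/2})-\log(\frac34-z^2)$ has derivative $-2z^2$. So the trajectory converges to $(1,0)$.

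In case II,
\[
G=\frac{(1-y)(5y-1)}{3(1+8y-2y^2)}=\frac1{18}-\frac{7(2y-1)^2}{18(1+8y-2y^2)}.
\]
Substitution shows that the curve $z=(5y-1)/(3+6y)$ is invariant; it corresponds to the $\mathrm{Spin}(7)$ metric of \cite{BS}. Our trajectory leaves $(1,0)$ into the region
\[
\tfrac15<y<1,\qquad0<z<\frac{5y-1}{3+6y}.
\]
It stays there, since $y$ decreases and $\dot z>0$ on the lower edge. Hence it converges to $(\frac15,0)$. Also $z\leq\frac1{18}$, because $G\leq\frac1{18}$.

In both cases $z$ is bounded, so \eqref{eq:H} shows that $H$ stays between positive constants and that the metric exists for all $\xi$. Since $z\to0$, it also shows that $H\to n-1$, $p_i\to1$ and $\xi^2s\to(n-1)(n-2)$. Thus $\bar X$ converges to an equilibrium $X_*$, and $\bar V\to0$ by \eqref{eq:h}. In the linearization at $X_*$, the variation $b$ of $\gamma_1-\gamma_2$ satisfies
\[
(\xi\partial_\xi)^2b+(n-2)\,\xi\partial_\xi b+c_*b=0,
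\]
with $c_*=6$ in case I and $c_*=80/9$ in case II. The other eigenvalues of $DF(X_*)$ are $-1$ and $-2(n-2)$, and $\bar V$ contributes $-n$. This proves (b).

In case II, \eqref{eq:h} and \eqref{eq:H} give
\[
\dot h_0=-\tfrac87h_0-\tfrac{12}7z^2(7+h_0),\quad h_1=4z-\tfrac17h_0(1-4z),\quad h_2=-3z-\tfrac17h_0(1+3z).
\]
Since $h_0(0)=0$ and $0\leq z\leq\frac1{18}$, we get $-\frac1{30}\leq h_0\leq0$. Hence $|h_j|\leq\frac29+\frac1{210}<\frac14$.
\end{proof}

\subsection{Solving the equations in the radial direction}
We look for a family $g(t)$ and a vector field $v=rV\partial_r$ such that $e=\frac12(\partial_tg+\mathcal L_vg)$ equals $-\Rc$. Introduce one more unknown $w$, put $U=(V,w)$, and define
\begin{equation}\label{eq:e}
e_i=\partial_t\gamma_i+p_iV\quad(i=1,2),\qquad e_0=w+n_1e_1+n_2e_2.
\end{equation}
We impose \eqref{eq:X}, \eqref{eq:bianchi}, and $r\partial_rV=e_0-V$. The last equation says that $e_0$ is the radial eigenvalue of $e$. These equations have the form
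\begin{equation}\label{eq:system}
r\partial_rX=F(X)+r^2M_1(X)(U,\gamma_t),\qquad r\partial_rU=M_2(X)(U,\gamma_t).
\end{equation}
Here the $M_j(X)$ are linear maps with entries polynomial in $p$, and the first two components of $M_1$ vanish. A subscript $t$ always denotes the time derivative at fixed $r$. If $p_1,p_2\in\{0,1\}$, then
\begin{equation}\label{eq:M2}
M_2(X)(U,0)=\big(w+(H-1)V\big)\,(1,-2H),
\end{equation}
and this map has eigenvalues $0$ and $-1-H$.

For $t<0$, set $\lambda=e^{-1/t^2}$, $\kappa=\lambda'/\lambda=2t^{-3}$, $\xi=r/\lambda$, and
\[
X^0=\bar X(\xi),\qquad U^0=\kappa\,(\bar V,2h_0)(\xi).
\]
Then $(\gamma^0_i)_t=-\kappa(p_i-1)$, and \eqref{eq:e} gives $e=\kappa h$. So $(X^0,U^0)$ solves the second equation in \eqref{eq:system} exactly, and solves the first with the term $r^2M_1$ omitted. Write
\[
X=X^0+Y,\qquad Y=(\eta,\zeta)\in\R^2\times\R^2,\qquad U=U^0+Z.
\]
The system becomes
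\begin{equation}\label{eq:YZ}
\begin{aligned}
r\partial_rY&=F(X)-F(X^0)+r^2M_1(X)(U^0+Z,\gamma^0_t+\eta_t),\\
r\partial_rZ&=M_2(X)(Z,\eta_t)+\big(M_2(X)-M_2(X^0)\big)(U^0,\gamma^0_t).
\end{aligned}
\end{equation}
In particular, $r\partial_r\eta=\zeta$.

\begin{proposition}\label{Side}
There are $t_1<0$, $\delta>0$, and a real analytic solution of \eqref{eq:YZ} on $[0,1]\times[t_1,0)$, even in $r$ at $r=0$, such that $Y=O(r^k)$ for each $t$ and
\[
|Y|+|Z|+|\eta_t|\leq\lambda^\delta.
\]
\end{proposition}

\begin{proof}
Fix $t_0<0$, and put $\lambda_0=\lambda(t_0)$ and $d=\epsilon|t_0|$, where $\epsilon\leq1/200$. We solve for complex $t$ near $t_0$. On the disc $|t-t_0|\leq4d$ we have $|\lambda|^2\leq\lambda_0^{1.9}$ and $|\kappa|\leq d^{-3}$. We will choose $\xi_0\in(0,1)$ first, then $\epsilon$, and finally take $|t_0|$ small. Constants are independent of $\epsilon$ and $t_0$. Observe that $e^{C/d}$ is smaller than any given negative power of $\lambda_0$ once $|t_0|$ is small.

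\smallskip
\emph{Step 1: the region $\xi\leq\xi_0$.}
In the variables $(\xi,t)$ we have $\eta_t=\partial_t\eta-\kappa\zeta$. For $W=(Y,\tilde Z)$, where $\tilde Z=\lambda_0\xi Z$, the system reads
\begin{gather*}
\xi\partial_\xi W=\mathcal F(\xi,W)+\mathcal G(\xi,t,W,\xi\partial_tW),\\
\mathcal F=\big(F(\bar X+Y)-F(\bar X),\ \tilde Z+M_2(\bar X+Y)(\tilde Z,0)\big).
\end{gather*}
The map $\mathcal F$ is analytic near $(0,0)$, independent of $t_0$, and zero when $W=0$. By Lemma \ref{Model}(a) and \eqref{eq:M2}, the eigenvalues of $A=D_W\mathcal F(0,0)$ are less than $k$. The map $\mathcal G$ is a polynomial in $W$ and $\xi\partial_tW$, affine in the latter. Each of its coefficients contains a factor $\lambda^2$, $\lambda^2/\lambda_0$ or $\lambda_0$, and so is $O(\lambda_0^{1/2})$. Its constant term is $\xi^2\lambda^2\kappa\,(0,0,h_1,h_2,0,0)$, which is $O(\lambda_0^{3/2})$ and divisible by $\xi^k$.

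On power series $W=\sum W_{ij}\xi^i(t-t_0)^j$, the norm
\[
\|W\|_0=\sum|W_{ij}|\frac{i!\,j!}{(i+j)!}(4\xi_0)^i(2d)^j
\]
is submultiplicative. It dominates $\sup|W|$ over $|\xi|\leq\xi_0$, $|t-t_0|\leq3d/2$. On series divisible by $\xi^k$, let $\|W\|_1=\|\xi\partial_\xi W\|_0$. Comparing coefficients gives
\[
\|W\|_0\leq\|W\|_1,\quad\|\xi\partial_tW\|_0\leq Cd^{-1}\|W\|_1,\quad\|(\xi\partial_\xi-A)^{-1}W\|_1\leq C\|W\|_0.
\]
Thus the map $W\mapsto(\xi\partial_\xi-A)^{-1}(\mathcal F-AW+\mathcal G)$ has Lipschitz constant at most $C(\xi_0+b+\lambda_0^{1/2}/d)$ on a small ball $\|W\|_1\leq b$. Fix $\xi_0$ small. For small $|t_0|$ the map has a fixed point with $\|W\|_1\leq C\lambda_0^{3/2}$, and therefore
\begin{equation}\label{eq:inner}
|Y|+|Z|\leq C\lambda_0^{1/2}\quad\text{for }|\xi|\leq\xi_0,\ |t-t_0|\leq3d/2.
\end{equation}
The map preserves the real series with $Y$ even and $\tilde Z$ odd in $\xi$, so $Y$ and $Z$ are real and even. Every term of $\mathcal G$ carries a factor $\xi$, so the coefficients of $\xi^i$ in $(Y,\xi Z)$, $i\geq k$, are determined recursively. Hence the solution does not depend on $t_0$.

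\smallskip
\emph{Step 2: coordinates for the region $\xi_0\lambda\leq r\leq1$.}
Let
\[
\sigma_0=t_0^{-2}-\log\xi_0,\qquad\Theta(t)=(t^{-2}-\log\xi_0)/\sigma_0,
\]
so that $|\Theta-1|\leq C\epsilon$ on our disc. Introduce $\sigma\in[0,\sigma_0]$ by
\[
r=\varrho^{\Theta(t)},\qquad\varrho=e^{\sigma-\sigma_0}.
\]
Then $\xi=\xi_0e^{\Theta\sigma}$. In the variables $(\sigma,t)$ we have
\[
\partial_\sigma=\Theta\,r\partial_r,\qquad\eta_t=\partial_t\eta-\Theta'(\log\varrho)\zeta.
\]

As a function of $\sigma$, the pair $(\bar X,\bar V)$ solves the system of Lemma \ref{Model}(b) multiplied by $\Theta$, with a fixed initial value. Exponential convergence to a linearly stable equilibrium persists, uniformly, for complex $\Theta$ near $1$. So there is $\theta\in(0,\frac12]$ such that, for all small $\epsilon$, the functions $X^0$ and $U^0$ are holomorphic on $|t-t_0|\leq4d$ and
\begin{equation}\label{eq:decay}
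|X^0-X_*|\leq Ce^{-\theta\sigma},\qquad|U^0|+|\gamma^0_t|\leq Cd^{-3}e^{-\theta\sigma}.
\end{equation}

Let $A_1=DF(X_*)$ and $A_2=M_2(X_*)(\,\cdot\,,0)$. By Lemma \ref{Model}(b) and \eqref{eq:M2}, we can choose norms on $\R^4$ and $\R^2$ in which $e^{\sigma A_1}$ and $e^{\sigma A_2}$ have norm at most one for $\sigma\geq0$. Put $\mu=\theta/10$. For $Y=\sum Y_j(t-t_0)^j$, define the submultiplicative norm
\[
\|Y\|=\sum|Y_j|\ell^j,\qquad\ell=d\exp(-\varrho^\mu)\in[d/e,d].
\]
For small $\epsilon$ we have $\|r^2\|\leq\varrho^{2-2\|\Theta-1\|}\leq\varrho$.

\smallskip
\emph{Step 3: the energy estimate.}
Fix $J$, and discard all powers of $t-t_0$ above $J$. Then \eqref{eq:YZ} is a system of ordinary differential equations in $\sigma$ for Taylor polynomials. We take its initial values from Step 1. The following estimates are independent of $J$. As long as $\|Y\|\leq1$, \eqref{eq:YZ} and \eqref{eq:decay} give
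\begin{equation}\label{eq:rem}
\begin{aligned}
\|\partial_\sigma Y-A_1Y\|&\leq\varpi\|Y\|+C\varrho\big(\|Z\|+\|\eta_t\|+d^{-3}e^{-\theta\sigma}\big),\\
\|\partial_\sigma Z-A_2Z\|&\leq\varpi\|Z\|+C\|\eta_t\|+Cd^{-3}e^{-\theta\sigma}\|Y\|,
\end{aligned}
\end{equation}
where $\varpi=C_0(\epsilon+\|Y\|+e^{-\theta\sigma})$.

Let $\mathsf D$ multiply the $j$th Taylor coefficient by $\sqrt{j/d}$. It plays the role of half a time derivative. Define
\[
E_j=|Y_j|+\varrho^\mu\sqrt{j/d}\,|\eta_j|+\varrho^{2\mu}|Z_j|,\quad E=\sum E_j\ell^j,\quad E^+=\sum\sqrt{j/d}\,E_j\ell^j.
\]
We have $\varrho^\mu\|\partial_t\eta\|\leq eE^+$, $\|\Theta'\|\leq C/d$ and $\varrho^\mu|\log\varrho|\leq C$. Moreover $\partial_\sigma\eta=\Theta\zeta$, and $\|\mathsf D(\Theta\zeta)\|\leq\|\Theta\|\|\mathsf D\zeta\|+\|\mathsf D\Theta\|\|\zeta\|$ by subadditivity of the square root. Therefore
\begin{equation}\label{eq:half}
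\varrho^\mu\|\eta_t\|+\|\mathsf D\partial_\sigma\eta\|\leq CE^++Cd^{-1}E.
\end{equation}
Also $\varrho^\mu d^{-3}e^{-\theta\sigma}\leq d^{-3}e^{-\mu\sigma_0}\leq1$ for small $|t_0|$, and $\partial_\sigma\ell^j=-\mu\varrho^\mu j\ell^j$. By \eqref{eq:rem} and \eqref{eq:half}, the upper right derivative of $E$ satisfies
\begin{align*}
\partial_\sigma E&\leq\Big(2\mu+\varpi+\frac{C\varrho^\mu}d\Big)E+\varrho^\mu\sum_j\big(C\sqrt{j/d}-\mu j\big)E_j\ell^j\\
&\quad+Cd^{-3}e^{-\theta\sigma_0}\varrho^{1-\theta}.
\end{align*}
Now $C\sqrt{j/d}-\mu j\leq C^2/(4\mu d)$ for every $j$. Fix $\epsilon$ with $C_0\epsilon\leq\mu/2$. As long as $\|Y\|\leq\epsilon$, Gronwall's inequality gives
\[
E\leq Ce^{3\mu\sigma_0+C/d}\big(E(0)+d^{-3}e^{-\theta\sigma_0}\big).
\]
By \eqref{eq:inner} and Cauchy's estimates, $E(0)\leq Cd^{-1}\lambda_0^{1/2}$. Since $e^{-\sigma_0}=\xi_0\lambda_0$, it follows that $E\leq\lambda_0^{6\mu}$ when $|t_0|$ is small. So the condition $\|Y\|\leq\epsilon$ persists up to $\sigma_0$, and
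\[
\|Y\|+\|Z\|\leq C\lambda_0^{4\mu}\quad\text{on }[0,\sigma_0].
\]

Let $J\to\infty$. By the Arzel\`a--Ascoli theorem, a subsequence converges to a solution which satisfies the same bound, is $C^1$ in $\sigma$, and is holomorphic for $|t-t_0|<d/3$. Solutions in this class are determined by their Cauchy data, by the abstract Cauchy--Kovalevskaya theorem \cite{Nishida}. Hence the solution agrees locally with the classical analytic one, and it is the analytic continuation in $r$ of the solution from Step 1. In particular, the solutions for different $t_0$ fit together. Evaluating at $t=t_0$, and using Cauchy's estimate for $\partial_t\eta$, we obtain the proposition with $\delta=3\mu$.
\end{proof}

\subsection{Proof of Theorem \ref{Weak}}
Proposition \ref{Side} provides smooth metrics $g(t)$ and smooth vector fields $v=rV\partial_r$ on $\{r<1\}$. By \eqref{eq:implies}, $\partial_tg+\mathcal L_vg=-2\Rc$. By \eqref{eq:e},
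\begin{equation}\label{eq:ricci}
\Rc=-\kappa h(r/\lambda)+O(|\kappa|\lambda^\delta)
\end{equation}
in the sense of eigenvalues. By \eqref{eq:decay}, $|h|+|\bar V|\leq C(1+\xi)^{-\theta}$. Thus $|v|\leq C|\kappa|\lambda^\theta+\lambda^\delta$, which tends to zero. After moving $t_1$ closer to $0$, the flow $\Psi_t$ of $v$ starting at time $t_1$ maps $M=\{r<\frac12\}$ into $\{r<1\}$ for all $t<0$. Then $\Psi_t^*g(t)$ is a Ricci flow on $M\times[t_1,0)$. A translation of time makes the interval $[0,T)$.

Let $x_0$ be a point with $r=0$. It is fixed by $\Psi_t$. Since $\eta=O(r^k)$, the sectional curvature identified in the proof of Lemma \ref{Model} equals $\lambda^{-2}$ in case I and $24\lambda^{-2}$ in case II. Hence $|\Rm|(x_0,t)\geq\lambda^{-2}\to\infty$.

As $h$ is trace free, \eqref{eq:ricci} shows that $R\to0$ uniformly. It also shows that $|\Rc|\leq C|\kappa|$ everywhere, and that $\Rc$ is bounded outside $\{r\leq\sqrt\lambda\}$. This set has volume at most $C\sqrt\lambda$, and the total volume is bounded. So every $L^q$ norm of $\Rc$ with $q<\infty$ is bounded.

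Now consider case II. The positive function $1-\bar V=u'/\xi$ tends to $1$ at $0$ and at infinity. Along a trajectory of $v$ with $r>0$ we therefore have, for $t_1$ close to $0$,
\[
\frac d{dt}\log\xi=V-\kappa=|\kappa|(1-\bar V)+O(\lambda^\delta)\geq|\kappa|/C.
\]
Since $h=O(\xi^2)$ at the origin, it follows that
\[
\int_{t_1}^0|\Rc|(\Psi_t(x),t)\,dt\leq C+C\int_0^\infty|h|\,\frac{d\xi}\xi<\infty,
\]
uniformly in $x$. The bound also holds at $x_0$, where $h=0$. Finally, Lemma \ref{Model}(c) and \eqref{eq:ricci} give
\[
\int_{t_1}^t\sup_M|\Rc|\leq\frac14\log\frac1{\lambda(t)}+C\leq\frac18\log|\Rm|(x_0,t)+C.
\]
This completes the proof.

\section{Proof of Theorem \ref{Four}}\label{sec:four}

We use the following result of Bamler \cite[Theorems 2.40 and 2.46]{Bamler}; see also \cite[\S1]{BCDMZ}. Its validity for complete solutions of bounded curvature is explained in the appendix of \cite{BamlerPi}.

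\begin{lemma}[Bamler]\label{Tangent}
Let $(N^4,g(t))$, $t\leq0$, be a nonflat complete ancient solution of bounded curvature. Suppose that Perelman's entropy $\mu(g(t),\tau)$ is bounded below independently of $t$ and $\tau$. Then, for some $\tau_i\to\infty$, the flows $\tau_i^{-1}g(\tau_it)$, $t<0$, converge to the flow of a complete gradient shrinking soliton on an orbifold with isolated singularities. The metrics and the time vector fields converge smoothly on the regular part of the space-time. The soliton either has $R>0$ everywhere, or is a flat cone $\R^4/\Gamma$ with $\Gamma\neq\{1\}$.
\end{lemma}

\begin{proof}[Proof of Theorem \ref{Four}]
Taking a product with a flat factor, we may assume that $n=4$. Pull the flow back by the exponential map of $g(0)$, on a ball whose radius is a small fixed multiple of $\min\{r,\Lambda^{-1/2}\}$. After rescaling and enlarging $L$, we have a flow on the closed unit ball of $\R^4$ with
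\[
L^{-2}g_{\R^4}\leq g(t)\leq L^2g_{\R^4},\qquad|\Rm|(\cdot,0)\leq1.
\]
It suffices to bound $F=\max(1-|x|)^2|\Rm|(x,t)$ in terms of $L$.

Suppose that $F_i\to\infty$ along a sequence of such flows. Center space and time at a maximum point, and rescale both the flow and the coordinates so that $|\Rm|(0,0)=1$. We obtain flows on Euclidean balls of radius $\sqrt{F_i}/2$, for $-T_i\leq t\leq0$. They satisfy the same metric bounds, as well as $|\Rm|\leq4$ and $|\Rm|(\cdot,-T_i)\leq1/F_i$. Lemma \ref{Local}(a), with $D=\sqrt{F_i}/(4L)$, forces $T_i\to\infty$.

The metric bounds exclude collapsing. By Hamilton's compactness theorem \cite{HamiltonCompact}, a subsequence converges to a nonflat complete ancient solution $(N,g(t))$ of bounded curvature, with $L^{-4}g(0)\leq g(t)\leq L^4g(0)$. The coordinate maps subconverge to a bi-Lipschitz homeomorphism between $\R^4$ and $N$. Being ancient, the limit has $R\geq0$. The evolution of the volume form gives
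\begin{equation}\label{eq:intR}
\int_{-\infty}^0R(x,t)\,dt\leq8\log L\quad\text{for all }x\in N.
\end{equation}
The Euclidean Sobolev inequality holds on $(N,g(t))$ with a uniform constant. Together with $R\geq0$, this bounds the entropy from below. So Lemma \ref{Tangent} applies, and we rule out both of its alternatives.

Suppose that the soliton has $R>0$. Its potential function is proper and bounded below \cite{CZ}; the proof applies to orbifolds, since minimizing geodesics between regular points avoid the singular points. Backward in time, a regular worldline of the self-similar flow moves down the gradient of the potential, and so stays in a compact set. Along it, $R\geq\delta/|t|$ for $t\leq-1$ and some $\delta>0$. Thus the integral of $R$ over a long compact piece of the worldline exceeds $8\log L$. This integral is scale invariant, so smooth convergence contradicts \eqref{eq:intR}.

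Suppose that the soliton is $\R^4/\Gamma$. For small $\delta>0$, let $A=\{\delta\leq|y|\leq1/\delta\}/\Gamma$. Smooth convergence embeds $A$ almost isometrically in a rescaled time slice of $N$. Composing with the bi-Lipschitz homeomorphism and a dilation, we obtain an embedding $\iota:A\to\R^4$ which changes lengths of curves at most by a factor $L'$ independent of $\delta$.

Each hypersurface $\Sigma_s=\iota(\{|y|=s\})$ separates $\R^4$. Hence $|\iota^{-1}|$ extends to an $L'$-Lipschitz function on $\R^4$ which is locally constant outside $\iota(A)$. Place the origin on $\Sigma_\delta$. Then
\[
(s-\delta)/L'\leq|x|\leq L'(s+\pi\delta)\quad\text{for }x\in\Sigma_s.
\]
For small $\delta$, the shell $\{1/(2L')\leq|x|\leq2L'\}$ contains $\Sigma_1$ and misses $\Sigma_\delta\cup\Sigma_{1/\delta}$. It therefore lies in $\iota(A)$. The inclusion $\Sigma_1\subset\iota(A)$ is a homotopy equivalence, and it factors through the simply connected shell. So $\Gamma$ is trivial, a contradiction.
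\end{proof}

\end{document}
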